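\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\renewcommand{\P}{\mathbb P}
\renewcommand{\k}{\mathsf k}
\newcommand{\KK}{\mathsf K}
\newcommand{\Kinf}{\mathsf K^{\mathrm{inf}}}
\newcommand{\JJ}{\mathcal J}
\newcommand{\bul}{\bullet}
\newcommand{\op}{\mathrm{op}}
\newcommand{\modd}{\mathrm{mod{-}}}
\newcommand{\stmod}{\underline{\mathrm{mod}}{-}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
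\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\LSdim}{\underline{\mathrm{Sdim}}}
\DeclareMathOperator{\USdim}{\overline{\mathrm{Sdim}}}
\DeclareMathOperator{\Rdim}{Rdim}
\DeclareMathOperator{\Ddim}{Ddim}
\DeclareMathOperator{\gldim}{gldim}

\begin{document}

\title[Dimension of triangulated categories in positive characteristic]{Dimension of triangulated categories in positive characteristic: smooth dg algebras and abelian $p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the Rouquier, diagonal and Serre dimensions of a smooth compact dg algebra over a field of any characteristic $p>0$. We prove that the lower Serre dimension is at most the diagonal dimension. We prove that the Rouquier dimension is at most the upper Serre dimension, provided the latter is not in $[1,2)$. The main tool is an auxiliary algebra that does not lift modulo $p^2$. As an application we compute the Rouquier dimensions of the stable and derived categories of modular representations of every finite abelian $p$-group.
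\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Elagin and Lunts \cite{EL} compare several notions of dimension for the category $\Perf A$, where $A$ is a smooth and compact dg algebra over a field $\k$. The Rouquier dimension $\Rdim(A)$ is the least number of cones with which one object generates the category. The diagonal dimension $\Ddim(A)$ is the least number of cones with which one external product generates the diagonal bimodule. The lower and upper Serre dimensions $\LSdim(A)$ and $\USdim(A)$ are the slowest and the fastest rates at which the powers of the Serre functor shift homology.

On the basis of computed examples, Elagin \cite[Introduction, (5)]{E} expects that
\begin{equation}
\label{eq_conj}
\Rdim(A)\le \LSdim(A)=\USdim(A)\le \Ddim(A)
\end{equation}
whenever the two Serre dimensions agree. For smooth projective varieties the first inequality is Orlov's conjecture \cite{Or}. We study \eqref{eq_conj} in positive characteristic. We assume nothing about the size of the characteristic or about liftability, and the two Serre dimensions may differ.

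\begin{theorem}[See Propositions \ref{prop_ddim} and \ref{prop_rdim}]
\label{theorem_main}
Let $A$ be a nonzero smooth compact dg algebra over a field $\k$ of characteristic $p>0$.
\begin{enumerate}
\item If $\USdim(A)\notin[1,2)$ then $\Rdim(A)\le\USdim(A)$. If $\USdim(A)\in[1,2)$ then $\Rdim(A)\le 2$.
\item $\LSdim(A)\le \Ddim(A)$.
\item If $\k$ is perfect then $\Ddim(A)\le\max(3,\USdim(A)+1)$.
\end{enumerate}
\end{theorem}

On the interval $[1,2)$ our bound is weaker by one than the expected bound. We can remove this exception only after extending the field, see Proposition~\ref{prop_L}. Characteristic zero is not treated in this paper.

Both Serre dimensions of a smooth proper variety $X$ equal $\dim X$. Together with Rouquier's lower bound \cite[Prop.~7.16]{Rou} and Orlov's theorem on curves \cite{Or}, part (1) therefore gives $\Rdim(D^b(\coh X))=\dim X$ in positive characteristic. Parts (2) and (3) determine the diagonal dimension of a fractionally Calabi--Yau algebra of non-integral dimension $s>2$ over a perfect field: it equals $\lceil s\rceil$.

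Our main application uses non-commutative algebras whose Serre dimensions differ. Let $\stmod\k P$ denote the stable module category of a finite group $P$.

\begin{theorem}[See Section \ref{section_groups}]
\label{theorem_groups}
Let $P=\Z/q_1\times\ldots\times\Z/q_r$ be an abelian $p$-group, where $r\ge1$ and all $q_i>1$. Let $\k$ have characteristic $p$, and put $s=\sum_i 1/q_i$. Then
$$\Rdim(\stmod \k P)=2r-1-\lceil 2s\rceil,\qquad \Rdim(D^b(\modd\k P))=2r-\lceil 2s\rceil.$$
\end{theorem}

By induction and restriction, the same formulas hold for any finite group with Sylow $p$-subgroup $P$. For $P=(\Z/p)^r$ the stable category has the following dimensions.
$$
\begin{array}{|c||c|c|c|c|c|c|}
\hline
r & 1&2&3&4&5&6\\ \hline
p=2 & 0&1&2&3&4&5\\ \hline
p=3 & 0&1&3&4&5&7\\ \hline
p=5 & 0&2&3&5&7&8\\ \hline
\end{array}
$$
The first row is due to Rouquier \cite{Rou2}. For all $p$ the lower bound $r-1$ is proved in \cite{Op1} and \cite{BIKO}.

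\medskip
Let us mention other related work. Published cases of Orlov's conjecture include toric varieties \cite{FH}, \cite{HHL}; rational surfaces are treated in the preprint \cite{Glu}. Brav, Gao and Wang \cite{BGW} use the cyclotomic Frobenius to prove that certain Hochschild traces vanish, and deduce that Calabi--Yau dimension is non-negative. In characteristic $p$ they assume Hodge-to-de Rham degeneration, which makes the Frobenius injective \cite{Ma}. We go in the opposite direction: we force the Frobenius of a class to vanish, and conclude that the class \emph{is} a trace. The $K$-theoretic part of our argument rests on work of Land and Tamme \cite{LT} and of Levy and Sosnilo \cite{LS}. The idea of bounding generation time by the length of a Hochschild cycle that represents the unit appears in Bai and C\^ot\'e \cite{BC}.

\medskip
The paper is organized as follows.

Section~\ref{section_prelim} fixes notation and states the results that we quote.

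In Section~\ref{section_R} we construct an $\F_p$-algebra $R$ that has global dimension and Serre dimension three and has no flat lift to $\Z/p^2$.

In Section~\ref{section_traces} we show that, after tensoring with $R$, Hochschild classes with sufficiently positive coefficients become traces of morphisms.

In Section~\ref{section_ddim} we deduce the bounds on diagonal dimension from the following statement.

\begin{theorem}[See Proposition \ref{prop_retract}]
Let $A,B$ be nonzero smooth compact dg algebras over a perfect field of characteristic $p$. If $\USdim(A)<\LSdim(B\otimes R)$, then the identity of $\Perf A$ is a direct summand of a dg functor that factors through $\Perf (B\otimes R)$.
\end{theorem}

In Section~\ref{section_rdim} we pass from diagonal to Rouquier dimension by a nilpotence argument.

In Section~\ref{section_groups} we prove Theorem~\ref{theorem_groups}.

\section{Preliminary material}
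\label{section_prelim}

The field $\k$ has characteristic $p>0$ throughout. Modules are right modules and tensor products are derived. Derived categories carry their standard enhancements. We put $H_i=H^{-i}$, and write $X\ge a$ if $H_i(X)=0$ for $i<a$.

\subsection{Dimensions}

We write $\langle G\rangle_n$ for the objects obtained from $G$ by finite sums, shifts, summands and at most $n$ cones. A morphism is a \emph{$G$-ghost} if $\Hom^\bul(G,-)$ vanishes on it. By the ghost lemma \cite[Lemma 4.11]{Rou}, a composite of $n+1$ morphisms of cohomological functors, each vanishing on the shifts of $G$, vanishes on $\langle G\rangle_n$. Conversely, if in an $\Ext$-finite category all composites of $n+1$ $G$-ghosts vanish, then the category equals $\langle G\rangle_n$. To see this, take iterated cones of the maps $\Hom^\bul(G,X)\otimes G\to X$.

Let $A$ be smooth and compact. The Serre bimodule $A^*$ has the inverse $\Theta_A=\RHom_{A^e}(A,A^e)$, where $A^e=A^{\op}\otimes A$. Denote tensor powers of a bimodule $F$ by $F^w$. By \cite[Prop.~5.5]{EL},
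$$\LSdim(A)=\lim_w\frac{\min\{i\mid H_i((A^*)^w)\ne0\}}w,\qquad
\USdim(A)=\lim_w\frac{\max\{i\mid H_i((A^*)^w)\ne0\}}w.$$
The complex $\Theta_A^w$ is dual to $(A^*)^{w+1}$. Hence its lowest homology is in degree $-w\USdim(A)+o(w)$.

We use the following facts from \cite{EL} and \cite{E}. Serre dimensions are additive under tensor products, $\Ddim$ is subadditive, and $\Rdim\le\Ddim$. For basic finite-dimensional algebras $\Ddim\le\gldim$. The path algebra of a quiver with two vertices and at least two parallel arrows has both Serre dimensions equal to $1$. We denote by $K$ the Kronecker algebra, so that $\Perf K^{\otimes n}=D^b(\coh(\P^1)^n)$. All four dimensions of $K^{\otimes n}$ equal $n$.

\subsection{Hochschild homology and traces}

For an $A$-bimodule $F$ put $\HH(A,F)=F\otimes_{A^e}A$. For a perfect module $X$ with dual $X^\vee$, the evaluation $X^\vee\otimes_\k X\to A$ gives the trace
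$$\tr\colon \Hom(X,X\otimes_AF)=H_0(X\otimes_AF\otimes_AX^\vee)\to \HH_0(A,F).$$
It is natural in $F$ and compatible with extension of scalars. Evaluation at $1\in A$ gives a map $\varepsilon_A\colon\HH(A,A^*)\to\k$, which is onto on $H_0$ if $A\ne0$.

For smooth $A$ there is an isomorphism, natural in the bimodule $M$,
\begin{equation}
\label{eq_sigma}
\HH(A,\Theta_A\otimes_AM)\cong\RHom_{A^e}(A,M).
\end{equation}
Let $\sigma_A\in\HH_0(A,\Theta_A)$ correspond to $\id_A$. By duality for perfect bimodules, every class in $\HH_0(A,N)$ is the image of $\sigma_A$ under a morphism $\Theta_A\to N$.

\subsection{$K$-theory and topological cyclic homology}

We quote five results about dg algebras over $\F_p$. Here $\T$ is the circle group.

\begin{enumerate}
\item[(T1)] One has $\THH_*(\F_p)=\F_p[\mu]$ with $\deg\mu=2$ (B\"okstedt; see \cite[Section IV.4]{NS}). So the $\THH(\F_p)$-module $\F_p$ is the cofibre of $\mu$. The cyclic bar construction gives
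\begin{gather*}
\THH(A\otimes_{\F_p}B,M\otimes_{\F_p}N)=\THH(A,M)\otimes_{\THH(\F_p)}\THH(B,N),\\
\THH(A,M)\otimes_{\THH(\F_p)}\F_p=\HH(A/\F_p,M).
\end{gather*}
If $A$ and $M$ are linear over a perfect field $\k$, the last complex is $\HH(A/\k,M)$, because $\HH(\k/\F_p)=\k$.

\item[(T2)] For an ordinary ring $R$ and a bimodule $M$, the group $\THH^2(R,M)$ naturally classifies square-zero ring extensions of $R$ by $M$ \cite{Mac}, \cite{PW}.

\item[(T3)] We use $\TC$ in the form of \cite{NS}. It is the fibre of
$$\varphi-\mathrm{can}\colon \TC^-(A)=\THH(A)^{h\T}\to(\THH(A)^{tC_p})^{h\T}.$$
The Frobenius $\varphi$ is semilinear over the Frobenius for $\F_p$. There is a lift $\tilde\mu\in\TC_2^-(\F_p)$ of $\mu$ such that $\varphi(\tilde\mu)$ is invertible \cite[Cor.~IV.4.13]{NS}.

\item[(T4)] Let $\KK$ be non-connective $K$-theory and $\Kinf$ the fibre of the cyclotomic trace $\KK\to\TC$. Then $\Kinf$ sends Verdier localization sequences, taken up to summands, to fibre sequences. It inverts every map of dg algebras $\ge0$ which is surjective with nilpotent kernel on $H_0$ (\cite{DGM}, see also \cite[Section 3]{LT0}). The composite $\KK_0\to\TC_0\to\HH_0$ sends $[Z]$ to $\tr(\id_Z)$.

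\item[(T5)] Let $F$ be a bimodule over $E$. Let $T_E(F)=\bigoplus_{w\ge0}F^w$ be the tensor algebra and $E\oplus F[-1]$ the trivial square-zero extension. By \cite[Theorem 4.1]{LT},
$$\Kinf(E\oplus F[-1])\cong\Kinf(E)\times_{\Kinf(T_E(F))}\Kinf(E).$$
\end{enumerate}

\section{An algebra that does not lift modulo $p^2$}
\label{section_R}

A \emph{lift} of an $\F_p$-algebra is a flat associative $\Z/p^2$-algebra that reduces to it.

\begin{prop}
\label{prop_R}
There is a basic finite-dimensional $\F_p$-algebra $R$ such that
\begin{enumerate}
\item $\gldim(R)\le3$ and $\LSdim(R)=3$;
\item $R$ has no lift;
\item the composite $\THH(R,R^*)\to\HH(R,R^*)\xrightarrow{\varepsilon_R}\F_p$ has a section $j$ as a map of $\THH(\F_p)$-modules.
\end{enumerate}
\end{prop}

We start from a variant of Koblitz's example \cite[\S3]{BO}, modified so as to exclude non-commutative lifts too.

\begin{lemma}
\label{lemma_Q}
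There is a commutative local $\F_p$-algebra $Q$ of finite dimension prime to $p$ which has no lift.
\end{lemma}
\begin{proof}
Take
$$Q=\F_p[y_1,\ldots,y_6]/\big(y_1^{p^2},\ldots,y_6^{p^2},\ (y_1y_2)^p+(y_3y_4)^p+(y_5y_6)^p\big).$$
Suppose $\tilde Q$ is a lift, and lift the $y_i$ to it. All commutators lie in the ideal $p\tilde Q$, which is central. Hence $[y^p,z]=py^{p-1}[y,z]=0$, so the elements $x_i=y_i^p$ are central. Put $a=x_1x_2$, $b=x_3x_4$, $c=x_5x_6$. Since $x_i^p\in p\tilde Q$, we have $a^p=b^p=c^p=0$. Since $a+b\equiv-c$ modulo $p$, also $(a+b)^p=0$. By flatness,
\begin{equation}
\label{eq_kob}
\sum_{0<i<p}\tfrac1p\tbinom pi\,a^ib^{p-i}=0\quad\text{in }Q.
\end{equation}
Grade $Q$ by $\Z^3$, with $\deg y_{2i-1}=-\deg y_{2i}$ the $i$-th basis vector. The part of degree zero is $\F_p[u,v,w]/(u^{p^2},v^{p^2},w^{p^2},u^p+v^p+w^p)$, and there $a=u^p$, $b=v^p$. It maps to $\F_p[u,v]/(u^{p^2},v^{p^2})$ by $w\mapsto-u-v$. The image of the sum \eqref{eq_kob} is nonzero, a contradiction.

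If $p$ divides $\dim Q$, adjoin a variable $y_7$ with $y_7y_i=0$ for $1\le i\le7$. This adds one to the dimension and does not affect the argument.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_R}]
Let $V$ be the underlying space of $Q$. Let $K_V$ be the path algebra with two vertices and arrow space $V$. Choose a basis $s_0=1,s_1,\ldots,s_e$ of $Q$ consisting of units. Each $s_i$ acts on $V$, and hence on $K_V$.

Let $J$ be the category with objects $0,1$ and arrows $\alpha_0,\ldots,\alpha_e\colon0\to1$. Let $J\times J$ act on $K_V$, with $\alpha_i$ in either factor acting by $s_i$. Define
$$R=\bigoplus_{\gamma\in\mathrm{Mor}(J\times J)}K_V\gamma,\qquad (a\gamma)(a'\gamma')=a\gamma(a')\,\gamma\gamma',$$
where $\gamma\gamma'=0$ for non-composable morphisms. The quiver of $R$ is an oriented cube with multiple edges. It is connected and has length $3$. So $\gldim(R)\le3$ and the centre of $R$ is $\F_p$.

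(1) Grade $R$ by $\Gamma=\Z^{e+1}\times\Z^{e+1}$, assigning distinct basis vectors to the arrows of the two factors. The group $\Gamma$ acts on $K_V$, and $R$ is the twist of $R'=K_V\otimes\F_pJ\otimes\F_pJ$ by this action. Twisting gives an equivalence between graded $R$-modules and graded $R'$-modules which preserves underlying spaces \cite{Zh} and sends $R$ to $R'$. It commutes with the Serre functors of the derived categories. Hence $(R^*)^w$ and $(R'^*)^w$ have homology in the same degrees, and $\LSdim(R)=\LSdim(R')=3$.

(2) Suppose $R$ has a lift. Then it has a $\Gamma$-graded lift $\tilde R$. Indeed, the associator of any homogeneous lift of the multiplication is $p$ times a Hochschild cocycle of $\Gamma$-degree zero. This cocycle is a coboundary, hence the coboundary of a cochain of degree zero. Lift the eight vertex idempotents to orthogonal idempotents $e_{\nu,w}$ of degree zero. Here $\nu\in\{0,1\}$ is a vertex of $K_V$ and $w$ is an object of $J\times J$.

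Put $\tilde V_w=e_{1,w}\tilde Re_{0,w}$. For $\gamma\colon w\to w'$ let $L^\nu_\gamma$ be the part of $e_{\nu,w'}\tilde Re_{\nu,w}$ of degree $\deg\gamma$. It is free of rank one. The products
$$L^1_\gamma\otimes\tilde V_w\longrightarrow(e_{1,w'}\tilde Re_{0,w})_{\deg\gamma}\longleftarrow\tilde V_{w'}\otimes L^0_\gamma$$
are bijective, as they are bijective modulo $p$. They give an isomorphism $\tilde V_w\to\tilde V_{w'}$, defined up to a scalar and compatible with composition up to scalars.

Use the arrows $\alpha_0$ to identify the four modules $\tilde V_w$ with one module $\tilde V$. The two factors of $J\times J$ then give automorphisms $g_i$ and $h_j$ of $\tilde V$ that lift $s_i$ and $s_j$. They satisfy $g_ih_j=\lambda_{ij}h_jg_i$ with $\lambda_{ij}\equiv1$ modulo $p$. Taking determinants and using $p\nmid\dim V$, we get $\lambda_{ij}=1$.

Let $\mathcal G,\mathcal H\subset\End\tilde V$ be the subalgebras generated by the $g_i$ and by the $h_j$. Let $v$ lift $1\in Q$. By Nakayama's lemma $\mathcal Gv=\tilde V=\mathcal Hv$. If $g\in\mathcal G$ and $gv=0$, then $g\tilde V=\mathcal Hgv=0$. Hence $\mathcal G\cong\tilde V$ is free and $\mathcal G/p\cong Q$. This contradicts Lemma~\ref{lemma_Q}.

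(3) In any square-zero extension of $R$ by the bimodule $R$, the element $p\cdot 1$ is a central element of the kernel, that is, a scalar. If it were nonzero, the extension would be a lift. So $p=0$ in every such extension.

Choose $m\in R^*$ with $m(1)=1$. It defines a module map $\THH(\F_p)\to\THH(R,R^*)$; let $\theta$ be the image of $1$. The dual space of $\THH_2(R,R^*)$ is $\THH^2(R,R)$. Let $\eta$ be a class in this space, and let $\eta'\in\THH^2(\F_p,\F_p)$ be obtained by restricting $\eta$ to $\F_p$ and pushing out along $m$. By naturality $\langle\eta,\mu\theta\rangle=\langle\eta',\mu\rangle$. By (T2), $\eta'$ is the class of an extension of $\F_p$ in which $p=0$. Such an extension splits, so $\eta'=0$.

Therefore $\mu\theta=0$, and our module map factors through a map $j\colon\F_p\to\THH(R,R^*)$. Its composite with $\varepsilon_R$ is an endomorphism of the discrete module $\F_p$ that fixes $1$. Hence it is the identity.
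\end{proof}

For a $\k$-algebra $B$ we write $B\otimes R$ for $B\otimes_{\F_p}R$.

\section{Traces of twisted endomorphisms}
\label{section_traces}

Call an invertible bimodule $F$ \emph{positive} if for every $a$ one has $F^w\ge a$ for all large $w$.

\begin{prop}
\label{prop_trace}
Let $\k$ be perfect. Let $E_0$ be a smooth compact dg algebra and $F_0$ an invertible $E_0$-bimodule. Suppose that the bimodule $F=F_0\otimes R^*$ over $E=E_0\otimes R$ is positive. Then for every $\xi\in\HH_0(E_0,F_0)$ there are $\Phi\in\Perf E$ and $z\colon\Phi\to\Phi\otimes_EF$ such that
$$(1\otimes\varepsilon_R)(\tr z)=\xi.$$
\end{prop}

The proof needs (T4) for certain algebras with homology in negative degrees. We obtain this by the method of Levy and Sosnilo \cite{LS}. For completeness we give the argument in our situation.

\begin{definition}
Let $U(A)$ be the smallest class of $A$-modules that contains $A$ and is closed under sums, summands, extensions and $[1]$. We say that $A$ has \emph{width $\le d$} if there are $a,e\ge0$ with $a+e\le d$ such that $A\ge-a$, and $X[e]\in U(A)$ for every module $X\ge0$.

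Let $A\to T\to A$ be algebra maps whose composite is the identity, and write $T=A\oplus I$. We call $T$ \emph{nilpotent} over $A$ if, for some $m$, the multiplication $I^m\to I$ factors through a bimodule $J$ such that $X\otimes_AT\ge0$ and $X\otimes_AJ\ge1$ for all $X\ge0$.
\end{definition}

An algebra $A\ge0$ has width $0$. A smooth compact algebra $A$ has finite width. Indeed, the diagonal is a summand of a finite extension of shifts of $A\otimes_\k A$. So every module $X$ is a summand of a finite extension of the same shifts of $X\otimes_\k A$.

\begin{lemma}
\label{lemma_width}
If $A$ has finite width and $T$ is nilpotent over $A$, then $\Kinf(A)\to\Kinf(T)$ is an equivalence.
\end{lemma}
\begin{proof}
We use induction on the width $d$. For $d=0$ we have $A,T\ge0$ and $H_0(I)^m=0$, so (T4) applies. Let $d\ge1$.

The compact object $A$ generates a weight structure on $D(A)$ whose non-negative part consists of the modules $\ge0$ \cite[Theorem 5]{Pa}. The object $A$ has weights in $[-a,0]$. So it lies in the thick subcategory generated by an object $P$ of the heart. This $P$ need not be perfect. It satisfies $P\ge0$, and $\RHom_A(P,X)\ge0$ for all $X\ge0$.

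For an $A$-bimodule $N$ put $N'=\RHom_A(P,P\otimes_AN)$. Then $A'=\REnd_A(P)\ge0$, $T'=\REnd_T(P\otimes_AT)\ge0$ and $J'\ge1$. Hence $T'$ is nilpotent over $A'$, and $\Kinf(A')\cong\Kinf(T')$ by the case $d=0$. We have compatible localization sequences
$$\Perf A\to\Perf A'\to\Perf A_1,\qquad\Perf T\to\Perf T'\to\Perf T_1,$$
where $A_1$ and $T_1$ are the endomorphism algebras of $A'$ and $T'$ in the quotients. It remains to show that $T_1$ is nilpotent over $A_1$ and that $A_1$ has width $\le d-1$.

The category $D(A_1)\subset D(A')$ is the right orthogonal to $\Perf A$. It consists of the modules $Y$ with $Y\otimes_{A'}P=0$. Since $A$ lies in the thick subcategory generated by $P$, evaluation gives
$$N'\otimes_{A'}P\cong P\otimes_AN.$$
This has two consequences. First, each functor $-\otimes_{A'}N'$ preserves $D(A_1)$. Second, a $T'$-module lies in $D(T_1)$ if and only if its underlying $A'$-module lies in $D(A_1)$. So the augmented monad $-\otimes_{A_1}T_1$ is the restriction of $-\otimes_{A'}T'$ to $D(A_1)$. The restriction of $-\otimes_{A'}J'$ shows that $T_1$ is nilpotent over $A_1$.

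Next, there is a triangle $P\otimes_A\RHom_A(P,A)\to A'\to A_1$. We have $\RHom_A(P,A)\ge-a$ and $P[e]\in U(A)$, so its first term is $\ge-d$. Hence $A_1\ge1-d$. Finally, an $A_1$-module $Y\ge0$ lies in $U(A')$, so $Y=Y\otimes_{A'}A_1$ lies in $U(A_1)$.
\end{proof}

\begin{lemma}
\label{lemma_sz}
Let $E$ be smooth and compact, and let $F$ be a positive $E$-bimodule. Then $\Kinf(E\oplus F[-1])\to\Kinf(E)$ is an equivalence.
\end{lemma}
\begin{proof}
Since $E$ has finite width, there is $m$ such that $X\otimes_EF^m\ge1$ for all $X\ge0$. Consider the generator $G=\bigoplus_{i=0}^{m-1}F^{-i}$ of $\Perf E$. We have $\RHom(G,X)\ge0$ if and only if $X\otimes_EF^i\ge0$ for $0\le i<m$. This condition implies
$$\RHom(G,X\otimes_EF)\ge0,\qquad\RHom(G,X\otimes_EF^m)\ge1.$$
So after replacing $E$ by the Morita equivalent algebra $\REnd(G)$, the tensor algebra $T_E(F)$ becomes nilpotent, with $J=\bigoplus_{w\ge m}F^w$. Now apply Lemma~\ref{lemma_width} and (T5).
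\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_trace}]
By (T1), the section $j$ of Proposition~\ref{prop_R} gives a map of $\THH(\F_p)$-modules
$$\HH(E_0,F_0)=\THH(E_0,F_0)\otimes_{\THH(\F_p)}\F_p\xrightarrow{1\otimes j}\THH(E,F).$$
Let $x$ be the image of $\xi$, and let $\bar x$ be the image of $x$ in $\HH_0(E,F)$. Then $\mu x=0$ and $(1\otimes\varepsilon_R)\bar x=\xi$. We show that $\bar x$ is a trace.

Put $N=F[-1]$ and $C=E\oplus N$. The inclusion $N\subset C$ sends $x$ to a class $y\in\THH_{-1}(C)$, and $\mu y=0$. Consider the transfer
$$t\colon\THH(C)[1]\cong(\T_+\otimes\THH(C))^{h\T}\to\TC^-(C).$$
It is linear over $\TC^-(\F_p)$, which acts on the source through $\THH(\F_p)$. Its composite with the map to $\THH(C)$ is the Connes operator $d$.

We have $\mathrm{can}(ty)=0$, because the $C_p$-Tate construction vanishes on induced $\T$-spectra. We also have $\tilde\mu\cdot ty=t(\mu y)=0$. Since $\varphi(\tilde\mu)$ is invertible, it follows that $\varphi(ty)=0$. Hence $ty$ lifts to $\TC_0(C)$. Subtract from this lift its image under $C\to E\to C$. This does not change its image $dy$ in $\THH_0(C)$, and it gives a class in the relative group of the split surjection $C\to E$. By Lemma~\ref{lemma_sz} the relative groups of $\KK$ and $\TC$ agree. So there is $Z\in\Perf C$ with
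$$\tr(\id_Z)=d\bar y\in\HH_0(C,C),$$
where $\bar y$ is the image of $y$ in Hochschild homology over $\k$.

The projection $\delta\colon C\to N$ is a derivation. So it defines a morphism of $C$-bimodules $C\to N[1]=F$. Tensoring with $Z$ gives a map $Z\to\Phi\otimes_EF$, where $\Phi=Z\otimes_CE$. By adjunction we obtain $z\colon\Phi\to\Phi\otimes_EF$. By naturality, $\tr z$ is the image of $\tr(\id_Z)$ under
$$\HH_0(C,C)\xrightarrow{\cap\,\delta}\HH_0(C,F)\to\HH_0(E,F).$$
The class $\bar x$ is represented by a sum of chains $n\otimes a_1\otimes\ldots\otimes a_l$ with $n\in N$, $a_i\in E$. The operator $d$ sends such a chain to the signed sum of its cyclic rotations, each preceded by $1$. The cap product sends $c_0\otimes c_1\otimes c_2\otimes\ldots$ to $\pm c_0\delta(c_1)\otimes c_2\otimes\ldots$. It kills every rotation except the one with $c_1=n$, and from that one it recovers the original chain. So $\tr z=\bar x$ up to an overall sign, which we absorb in $z$.
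\end{proof}

\section{Diagonal dimension}
\label{section_ddim}

\begin{prop}
\label{prop_retract}
Let $\k$ be perfect. Let $A,B$ be nonzero smooth compact dg algebras with $\USdim(A)<\LSdim(B)+3$, and put $B'=B\otimes R$. Then the diagonal bimodule $A$ is a direct summand of $\Phi\otimes_{B'}\Psi$ for some perfect bimodules ${}_A\Phi_{B'}$ and ${}_{B'}\Psi_A$. In particular,
$$\Ddim(A)\le\Ddim(B)+3.$$
\end{prop}
\begin{proof}
Take $E_0=A^{\op}\otimes B$ and $F_0=\Theta_A\otimes B^*$. The lowest homology of $(F_0\otimes R^*)^w$ is in degree $w(\LSdim(B)+3-\USdim(A))+o(w)$, so $F_0\otimes R^*$ is positive. Choose $\theta\in\HH_0(B,B^*)$ with $\varepsilon_B(\theta)=1$. Proposition~\ref{prop_trace} for $\xi=\sigma_A\otimes\theta$ gives a perfect bimodule $\Phi$ and a morphism
$$z\colon\Phi\to\Theta_A\otimes_A\Phi\otimes_{B'}B'^*\qquad\text{with}\qquad(1\otimes\varepsilon_{B'})(\tr z)=\sigma_A.$$

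Let $\Psi$ be the dual of $\Phi$ as a left $A$-module. Complete the evaluation to a triangle
$$\Phi\otimes_{B'}\Psi\to A\xrightarrow{\vartheta}M.$$
After applying $-\otimes_A\Phi$, the first map is split by the coevaluation. So $\vartheta\otimes_A\Phi=0$. Hence the change of coefficients $\Theta_A\to\Theta_A\otimes_AM$ kills $z$. By naturality of the trace it kills $\sigma_A$. Under \eqref{eq_sigma} the image of $\sigma_A$ is $\vartheta$. So $\vartheta=0$ and the evaluation splits.

The functor $\Phi\otimes_{B'}-\otimes_{B'}\Psi$ takes external products of perfect modules to such products. Therefore $\Ddim(A)\le\Ddim(B')\le\Ddim(B)+3$.
\end{proof}

\begin{prop}
\label{prop_ddim}
Let $A$ be a nonzero smooth compact dg algebra. Then $\LSdim(A)\le\Ddim(A)$. If $\k$ is perfect, then $\Ddim(A)\le n$ for every integer $n\ge3$ with $n>\USdim(A)$.
\end{prop}
\begin{proof}
For the upper bound take $B=K^{\otimes(n-3)}$ in Proposition~\ref{prop_retract}.

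For the lower bound we may pass to $\bar\k$, since this preserves $\LSdim$ and does not increase $\Ddim$. Let $j$ be an integer with $0\le j<\LSdim(A)$. Proposition~\ref{prop_retract} for the pair $(K^{\otimes(j+3)},A)$ gives $j+3\le\Ddim(A)+3$. Hence $\Ddim(A)\ge\LSdim(A)-1$. Applying this to tensor powers, we get
$$a\Ddim(A)\ge\Ddim(A^{\otimes a})\ge a\LSdim(A)-1$$
for all $a\ge1$. Now let $a\to\infty$.
\end{proof}

\section{Rouquier dimension}
\label{section_rdim}

The next proposition saves one cone. Its proof does not use the characteristic.

\begin{prop}
\label{prop_nil}
Let $A$ be a smooth compact dg algebra and $n\ge1$. Suppose $\Ddim(A)\le n$ and $\USdim(A)<n$. Then there is $G\in\Perf A$ such that, for every field extension $L/\k$, all composites of $n$ $G_L$-ghosts in $\Perf A_L$ vanish. In particular, $\Rdim(A)\le n-1$.
\end{prop}

Write $H$ for total homology. We say that a class in $\HH_*(A,N)$ has \emph{length $\le l$ and symbol $s\in\HH_l(HA,HN)$} if it is represented by a cycle in $\bigoplus_{i\le l}N\otimes A^{\otimes i}[i]$ whose top component represents $s$. Symbols need not be unique.

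\begin{lemma}
\label{lemma_symbol}
\begin{enumerate}
\item If $A\in\langle A\otimes_\k A\rangle_n$, then $\sigma_A$ has length $\le n$.
\item Let $N'\to N''\to N\xrightarrow{f}N'[1]$ be a triangle of bimodules with $Hf=0$. Then $f$ sends a class of length $\le l$ and symbol $s$ to a class of length $\le l-1$ and symbol $\pm\partial s$. Here $\partial$ is the connecting map of the sequence $0\to HN'\to HN''\to HN\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\mathcal B$ be the bar resolution of $A$, filtered by length. Each map $\mathcal B/\mathcal B_{\le i-1}\to\mathcal B/\mathcal B_{\le i}$ vanishes on homology. By the ghost lemma $A\to\mathcal B/\mathcal B_{\le n}$ is zero. So $\id_A$ lifts to $\mathcal B_{\le n}$, and $\sigma_A$ comes from $\Theta_A\otimes_{A^e}\mathcal B_{\le n}$.

(2) Represent $f$ by a map of dg bimodules, and choose a $\k$-linear null-homotopy $h$ of it. Let $b$ be the part of the Hochschild differential that lowers length. For a cycle $x$, the cycle $f(x)$ is homologous to $-(bh+hb)x$. This has length $\le l-1$ and top component $-(bh+hb)x_l$. On the other hand, $h$ gives a $\k$-linear splitting of the homology sequence. The commutator of such a splitting with $b$ computes $\partial$.
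\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_nil}]
After changing the generator we may assume that $A\in\langle A\otimes_\k A\rangle_n$. Write $\Theta$ for the inverse Serre functor. Order the set $\Z\times\Z_{\ge0}$ lexicographically, and put
$$Z_{(e,w)}=\Theta^wA[e+nw].$$
For perfect $Z,X$ let $\Hom(Z,X)^{\ge\alpha}$ be spanned by the maps that factor through some $Z_\beta$ with $\beta\ge\alpha$. Composition on either side preserves this filtration.

Since $\USdim(A)<n$, for given $Z$ and $\alpha$ only finitely many $\beta\ge\alpha$ have $\Hom(Z,Z_\beta)\ne0$. Let $Z\to Z^\alpha$ be the universal map to a finite sum of these $Z_\beta$. Then $\Hom(Z,X)^{\ge\alpha}$ is the image of $\Hom(Z^\alpha,X)$.

For $\alpha\le(0,0)$ we have $\Hom(A,X)^{\ge\alpha}=\Hom(A,X)$. For $\alpha\ge(0,0)$ only finitely many different maps $A\to A^\alpha$ occur. Let $G$ be the sum of $A$, of these objects $A^\alpha$, and of the cones of these maps. The construction commutes with field extension, so it suffices to treat $L=\k$.

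Let $Y_{i-1}\to Y_i[1]$, $i=1,\ldots,n$, be $G$-ghosts, with composite $f\colon Y_0\to Y_n[n]$. Consider the filtered graded $HA$-modules
$$V(X)=\bigoplus_j\Hom(A[j],X),\qquad W=\bigoplus_j\Hom(\Theta A[j],Y_0).$$
They are finite-dimensional and their filtrations are exhaustive. For each nonzero homogeneous vector there is a largest $\alpha$ such that the vector lies in the step $\ge\alpha$.

Put $N(X)=Y_0^\vee\otimes_\k X$. Then $\HH(A,N(X))=\RHom(Y_0,X)$. By Serre duality $HN(X)=\Hom_\k(W,V(X))$. Let $\JJ(X)\subset HN(X)$ be the sub-bimodule of maps that preserve the filtrations.

\emph{Step 1.} Complete the $i$-th ghost to a triangle $Y_i\to E_i\to Y_{i-1}\to Y_i[1]$. We claim that the sequence
\begin{equation}
\label{eq_J}
0\to\JJ(Y_i)\to\JJ(E_i)\to\JJ(Y_{i-1})\to0
\end{equation}
is exact. Apply $\Hom^\bul(-,X)$ to the triangle on $A\to A^\alpha$, for $X=Y_i,E_i,Y_{i-1}$. By the ghost condition the three long exact sequences form a short exact sequence of acyclic complexes. So their images also form short exact sequences. Since a shift only translates the first coordinate of $\alpha$, we find that
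$$0\to V(Y_i)^{\ge\alpha}\to V(E_i)^{\ge\alpha}\to V(Y_{i-1})^{\ge\alpha}\to0$$
is exact for every $\alpha$. A homogeneous basis of $W$ adapted to the filtration exhibits \eqref{eq_J} as a direct sum of such sequences.

\emph{Step 2.} Choose $c\colon\Theta_A\to N(Y_0)$ that sends $\sigma_A$ to $\id_{Y_0}$. We claim that $Hc$ takes values in $\JJ(Y_0)$. Indeed, $c$ induces a natural map
$$\Theta Z\to\Hom^\bul(Y_0,Z)\otimes Y_0=\Hom^\bul(\Theta Z,Y_0)^*\otimes Y_0.$$
This is the same as an endomorphism of the functor $Z\mapsto\Hom^\bul(\Theta Z,Y_0)$. By Yoneda's lemma it is composition with some $u\in\End(Y_0)$. So $Hc$ sends $m\in\Hom^\bul(A,\Theta A)$ to the operator $w\mapsto\pm u\circ w\circ m$, which preserves the filtrations.

\emph{Step 3.} By Lemma~\ref{lemma_symbol}(1) and Step 2, the class $\id_{Y_0}$ has length $\le n$ and a symbol coming from $\HH_n(HA,\JJ(Y_0))$. Apply Lemma~\ref{lemma_symbol}(2) $n$ times, using \eqref{eq_J} and the naturality of $\partial$. We find that $f$ has length $0$ and a symbol coming from $\HH_0(HA,\JJ(Y_n))$. In other words, $f$ is the image of some $T\in\JJ(Y_n)$ under the composition map
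$$\Hom_\k(W,V(Y_n))=\Hom^\bul(A,Y_n)\otimes\Hom^\bul(Y_0,A)\to\Hom^\bul(Y_0,Y_n).$$

\emph{Step 4.} By Serre duality, $\Hom(Y_0,Y_n[n])$ is dual to the space of maps $g\colon\Theta Y_n[n]\to Y_0$. Such a map defines
$$g^\flat\colon V(Y_n)\to W,\qquad v\mapsto g\circ\Theta v[n].$$
By naturality of Serre duality, $\langle f,g\rangle$ is, up to sign, the supertrace of $g^\flat T$ on $W$. Since $\Theta Z_\beta[n]=Z_{\beta+(0,1)}$, this operator sends $W^{\ge\alpha}$ to $W^{\ge\alpha+(0,1)}$ for every $\alpha$. So it is nilpotent, and $\langle f,g\rangle=0$. As $g$ was arbitrary, $f=0$.
\end{proof}

\begin{prop}
\label{prop_L}
Let $\k$ be perfect and $L=\k(t_1,t_2,t_3)$. Then $\Rdim(A_L)\le\USdim(A)$ for every nonzero smooth compact dg $\k$-algebra $A$.
\end{prop}
\begin{proof}
Let $m\ge0$ be an integer with $m>\USdim(A)$, and put $A'=A\otimes K^{\otimes3}$. By Propositions~\ref{prop_ddim} and~\ref{prop_nil} there is $G\in\Perf A'$ such that any $m+3$ $G_L$-ghosts compose to zero. Let $P$ be the structure sheaf of the point $(t_1,t_2,t_3)\in(\P^1_L)^3$. The functor $X\mapsto X\boxtimes P$ has a left adjoint; let $G'$ be its value on $G_L$. If $f$ is a composite of $m$ $G'$-ghosts, then $f\boxtimes\id_P$ is a composite of $m$ $G_L$-ghosts.

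The derivation $\partial/\partial t_i$ is a class in $\HH^1(L/\k)$. It gives a natural transformation $\kappa_i\colon\id\to[1]$ of $\Perf A'_L$, which vanishes on objects defined over $\k$. By naturality its components are $G_L$-ghosts. Hence $\kappa_1\kappa_2\kappa_3\circ(f\boxtimes\id_P)=0$.

On $X\boxtimes P$ we have $\kappa_i=\kappa_i^X\boxtimes1+1\boxtimes\kappa_i^P$. The classes $\kappa_i^P$ form a basis of $\Ext^1(P,P)$, so their product is nonzero. The K\"unneth component with $\Ext^3(P,P)$ shows that $f=0$. Therefore $m\ge1$ and $\Rdim(A_L)\le m-1$.
\end{proof}

\begin{prop}
\label{prop_rdim}
Let $A$ be a nonzero smooth compact dg algebra. Then $\Rdim(A)\le\max(2,\USdim(A))$. If $\USdim(A)<1$, then $\Rdim(A)=0\le\USdim(A)$.
\end{prop}
\begin{proof}
First, $\Rdim(A)\le\Rdim(A_{\bar\k})$. Indeed, a generator $G$ over $\bar\k$ is defined over a finite extension $\k'$. For $X\in\Perf A$, a relation $X_{\bar\k}\in\langle G\rangle_n$ holds over a finite extension of $\k'$. Restricting scalars, we get $X\in\langle\mathrm{Res}_{\k'/\k}G\rangle_n$. So we may assume $\k=\bar\k$.

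The first claim follows from Propositions~\ref{prop_ddim} and~\ref{prop_nil} with $n=\max(3,\lfloor\USdim(A)\rfloor+1)$.

If $\USdim(A)<1$, Proposition~\ref{prop_L} gives $0=\Rdim(A_L)\le\USdim(A)$. So $\Perf A_L$ has finitely many indecomposable objects up to shift. Extension from $\bar\k$ to $L$ preserves indecomposability and reflects isomorphism. Hence the same holds for $\Perf A$.
\end{proof}

This completes the proof of Theorem~\ref{theorem_main}.

\section{Group algebras of abelian $p$-groups}
\label{section_groups}

In the notation of Theorem~\ref{theorem_groups}, put
$$\Lambda=\k P=\Lambda_1\otimes\ldots\otimes\Lambda_r,\qquad\Lambda_i=\k[x_i]/(x_i^{q_i}).$$
The theorem follows from the chain of inequalities
$$2r-\lceil2s\rceil\ \ge\ \Rdim(D^b(\modd\Lambda))\ \ge\ \Rdim(\stmod\Lambda)+1\ \ge\ 2r-\lceil2s\rceil.$$
We prove them in Propositions \ref{prop_upper}, \ref{prop_plusone} and \ref{prop_lower}.

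\begin{prop}
\label{prop_upper}
One has $\Rdim(D^b(\modd\Lambda))\le2r-\lceil2s\rceil$.
\end{prop}
\begin{proof}
Let $r=1$. Every complex is an extension of two complexes with zero differential, formed by its cycles and its boundaries. There are finitely many indecomposable modules, so the dimension is at most $1$.

Let $r\ge2$. Take the algebras $A_i$ given by Lemma~\ref{lemma_res} below for $q=q_i$, and put $A=\bigotimes A_i$. Localizations are compatible with tensor products. So
$$D^b(\modd\Lambda)=\Perf\Big(\bigotimes\nolimits_i\REnd_{\Lambda_i}(\k)\Big)$$
is a localization of $\Perf A$ up to summands, and its dimension is at most $\Rdim(A)$. We have $\USdim(A)=2r-2s+2s/m\ge2$. For large $m$ the integer part of this number is $2r-\lceil2s\rceil$. Now apply Proposition~\ref{prop_rdim}.
\end{proof}

The following construction is modelled on Orlov's treatment of graded Gorenstein algebras \cite{Or2}.

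\begin{lemma}
\label{lemma_res}
Let $q\ge2$ and $m\ge1$. Up to summands, $D^b(\modd\k[x]/(x^q))$ is a dg localization of $\Perf A$ for a smooth compact dg algebra $A$ with
$$\USdim(A)=2-\frac2q+\frac2{qm}.$$
\end{lemma}
\begin{proof}
Give $x$ weight $-m$ and let $\Omega=\REnd_{\k[x]/(x^q)}(\k)$. The space $H^i(\Omega)$ is one-dimensional for every $i\ge0$. It has weight $jqm$ for $i=2j$, and weight $(jq+1)m$ for $i=2j+1$. Adjoin a central variable $v$ of degree $0$ and weight $1$. Let $\mathcal D$ be the category of perfect weight-graded $\Omega[v]$-modules. It is generated by free modules $P_i$, $i\in\Z$, with $\RHom(P_i,P_j)=\Omega[v]_{j-i}$.

Let $S_i$ be the one-dimensional quotient of $P_i$, and put $\ell=(q-1)m+1$. Under Koszul duality the $\Omega$-module $\k$ corresponds to the projective-injective module $\k[x]/(x^q)$. Combine the composition series of the latter with the Koszul complex of $v$. This gives two facts:
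\begin{enumerate}
\item[(a)] $S_i$ has a finite filtration with first factor $P_i$, last factor $P_{i-\ell}[1]$, and other factors shifts of $P_j$ with $i-\ell<j<i$;
\item[(b)] $\Hom^\bul(P_j,S_i)=0$ unless $j=i$, and $\Hom^\bul(S_i,P_j)=0$ unless $j=i-\ell$.
\end{enumerate}
Let $\mathcal N$ be the triangulated subcategory generated by all $S_i$, and put $\mathcal Q=\mathcal D/\mathcal N$.

We claim that $\Hom^\bul(P_i,P_j)$ is the same in $\mathcal Q$ as in $\mathcal D$ when $j>i-\ell$. By (a) and (b), $\Hom^\bul(S_a,S_b)=0$ for $b>a$. So every $N\in\mathcal N$ fits in a triangle $N_{\le i}\to N\to N_{>i}$, whose outer terms are built from the $S_a$ with $a\le i$ and $a>i$. By (b), every map $P_i\to N$ factors through $N_{\le i}$, and $\Hom^\bul(N_{\le i},P_j)=0$. The claim follows from the description of morphisms in $\mathcal Q$ by roofs.

By the claim and (a), any $\ell$ consecutive objects $P_i$ form a full exceptional collection in $\mathcal Q$. Hence $\mathcal Q=\Perf A$, where $A=\REnd(P_0\oplus\ldots\oplus P_{\ell-1})$ is smooth and compact. By (a), $P_{i-\ell}$ is the left mutation of $P_i$ through $P_{i-\ell+1},\ldots,P_{i-1}$. So the Serre functor sends $P_i$ to $P_{i-\ell}$. It follows that $\Theta_A^w$ is a sum of weight components $\Omega[v]_j$ with $|j-w\ell|<\ell$. Its top cohomological degree is $2w\ell/(qm)+O(1)$. Therefore $\USdim(A)=2\ell/(qm)$, which is the stated value.

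Finally, inverting $v$ identifies $\Perf\Omega=D^b(\modd\k[x]/(x^q))$, up to summands, with the quotient of $\mathcal D$ by the cones of $v$. This functor kills $\mathcal N$, so it is a localization of $\mathcal Q$.
\end{proof}

\begin{prop}
\label{prop_plusone}
For any non-semisimple finite-dimensional self-injective algebra $\Lambda$ one has $\Rdim(D^b(\modd\Lambda))\ge\Rdim(\stmod\Lambda)+1$.
\end{prop}
\begin{proof}
Let $G\in D^b(\modd\Lambda)$ be concentrated in degrees $[-w,w]$, and let $n=\Rdim(\stmod\Lambda)$. Choose a module $X\notin\langle G\rangle_{n-1}$ in $\stmod\Lambda$, where $\langle G\rangle_{-1}=0$. In the stable category of all modules form the universal $G$-ghosts $X=X_0\to X_1\to\ldots\to X_n$. Their composite is nonzero. Otherwise $X$ would be a summand of an $n$-step extension of sums of shifts of $G$, and so would lie in $\langle G\rangle_{n-1}$ by compactness \cite[Prop.~2.2.4]{BV}.

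For any module $Y$, the group $\Hom(G,Y[j])$ in the derived category vanishes for $j<-w$. It agrees with the stable group for $j>w+1$. Put $l=2w+2$, $Y_{-1}=X$ and $Y_i=(\Omega^{(i+1)l}X_i)[(i+1)l]$, where now $\Omega$ denotes the syzygy. The identity of $X$ and our chain lift to maps $Y_{-1}\to Y_0\to\ldots\to Y_n$ in the derived category, with nonzero composite.

Whenever $\Hom(G,Y_{i-1}[j])\ne0$, the group $\Hom(G,Y_i[j])$ agrees with the stable one. Hence $Y_{i-1}\to Y_i$ is a $G$-ghost for $i\ge1$. For the same reason $C\to X\to Y_0$ is a $G$-ghost for every map from a perfect complex $C$. Take for $C$ a long enough truncation of a projective resolution of $X$. Then $C\to Y_n$ is a nonzero composite of $n+1$ ghosts. So $C\notin\langle G\rangle_n$.
\end{proof}

The lower bound combines two known sources of ghosts: families of modules, as in \cite{Op2}, and Koszul objects, as in \cite{BIKO}.

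\begin{prop}
\label{prop_lower}
One has $\Rdim(\stmod\Lambda)\ge2r-1-\lceil2s\rceil$.
\end{prop}
\begin{proof}
A finite separable extension of $\k$ does not increase the dimension, and we make such extensions freely.

Order the $q_i$ increasingly. Each partial sum of $\sum1/q_i$ is a multiple of the next term. So the indices split into $\lfloor s\rfloor$ consecutive blocks on which the sum is $1$, and one more block with sum $\rho=s-\lfloor s\rfloor$ if $\rho>0$. Call the last index of a block its \emph{leader}. For a non-leader $i$ let $j(i)$ be its leader, and put $w_i=q_{j(i)}/q_i$.

Define $M=\bigotimes M_i$ as follows. For non-leaders put $M_i=\k$. For leaders put $M_j=\Lambda_j$, with one exception: if $0<\rho\le1/2$, put $M_r=\k[x_r]/(x_r^{\lfloor q_r/2\rfloor})$. Let $e$ be the number of non-leaders. Let $I$ be the set of indices for which $M_i$ is not free, and let $b=|I|$. In each of the cases $\rho=0$, $0<\rho\le1/2$ and $\rho>1/2$ we find
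$$e+b=2r-\lceil2s\rceil.$$

Let $u_i\in\HH^2(\Lambda_i)$ be the periodicity class, and let $\xi_i$ generate $\Ext^1_{\Lambda_i}(\k,\k)$. For a non-leader $i$ put $\kappa_i=x_{j(i)}^{w_i}\xi_i\in\Ext^1(M,M)$. Let $\kappa$ be the product of these $e$ classes. A leader $x_j$ occurs in $\kappa$ with exponent $q_j\sum_i 1/q_i-1$, where the sum is over its block. This exponent is less than $q_j$. In the exceptional case it is less than $\lfloor q_r/2\rfloor$, so this power of $x_r$ is stably nonzero on $M_r$. By the K\"unneth formula, $\kappa$ is not a torsion element over $\k[u_i\mid i\in I]$.

Let $G$ be any finitely generated module. For $c=(c_i)\in\mathbb A^e$ the substitution $x_i\mapsto x_i+c_ix_{j(i)}^{w_i}$, fixing the leaders, is an automorphism of $\Lambda$. Twisting $M$ by it gives a family $\mathcal M$ over $\k[c]$. The module $\Ext^\bul(G,\mathcal M)$ is finitely generated over $\k[c,u_1,\ldots,u_r]$ \cite{Gu}. By generic freeness it is flat over a dense open subset of $\mathbb A^e$. Twisting $G$ by an automorphism, which does not change its generation time, we may assume that this subset contains $0$. Then $\Ext^\bul(G,-)$ is exact on the first-order deformation of $M$ in the direction $c_i$. That extension has class $\kappa_i$. So each $\kappa_i$ is a $G$-ghost.

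The modules $\Ext^\bul(G,M)$ and $\Ext^\bul(M,M)$ are finitely generated over $\k[u_i\mid i\in I]$, since the other $u_i$ act on $M$ by zero. Choose a point $\mathfrak p=(y_1,\ldots,y_{b-1})$ of $\P^{b-1}$, with linear $y_i$, at which both modules are free and $\kappa$ does not vanish. Put $M^{(0)}=M$, and let $M^{(i)}$ be the cone of $y_i$ acting on $M^{(i-1)}$. The $y_i$ form a regular sequence on both localized modules. So, up to shifts,
\begin{align*}
\Hom^\bul(G,M^{(i)})_{\mathfrak p}&=\Ext^\bul(G,M)_{\mathfrak p}/(y_1,\ldots,y_i),\\
\Hom^\bul(M^{(i)},M)_{\mathfrak p}&=\Ext^\bul(M,M)_{\mathfrak p}/(y_1,\ldots,y_i).
\end{align*}
Omitting shifts, consider the chain of the connecting maps followed by the $\kappa_i$:
$$M^{(b-1)}\to\ldots\to M^{(0)}=M\to M\to\ldots\to M.$$
Each of its $e+b-1$ maps is killed by $\Hom^\bul(G,-)_{\mathfrak p}$. The composite is nonzero at $\mathfrak p$, since it corresponds to the class of $\kappa$ modulo $\mathfrak p$.

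The functors $\Hom^\bul(-,Y)_{\mathfrak p}$ vanish on perfect complexes, so they are cohomological functors on $\stmod\Lambda$. By the ghost lemma $M^{(b-1)}\notin\langle G\rangle_{e+b-2}$ in $\stmod\Lambda$. Hence the dimension is at least $e+b-1$.
\end{proof}

\end{document}
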